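\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\N}{\mathcal N}

\title{K-contact structures on the $5$--sphere which are not Sasakian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many K-contact forms on $S^5$ which are not Sasakian.
The Reeb flow of each form is a circle action with a single exceptional orbit,
and it preserves no transverse complex structure. The orbit spaces are
symplectic rational homology projective planes with one cyclic singularity and
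simply connected smooth locus. They are obtained from rational surfaces by
joining two nodal curves through a toric neck and performing one Luttinger
surgery. Varying the surgery, we find infinitely many homeomorphic but pairwise
non-diffeomorphic simply connected $4$--manifolds with $b_2=1$ bounded by the
lens space $L(19,9)$. These give infinitely many circle actions on $S^5$ which
are topologically but not smoothly conjugate.
\end{abstract}

\maketitle

\section{Introduction}

A contact form $\eta$ on a closed manifold is called \emph{K-contact} if its Reeb
flow preserves a $d\eta$--compatible complex structure on $\ker\eta$, and
\emph{Sasakian} if this complex structure can be chosen to be integrable. If the
Reeb flow is a circle action, then $\eta$ is K-contact and the orbit space is a
symplectic orbifold, which is K\"ahler when $\eta$ is Sasakian
\cite[Chapter~7]{BG}. In dimension three every K-contact form is Sasakian.

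Boyer and Galicki \cite{BG} asked for simply connected manifolds which are
K-contact but not Sasakian. Examples were given by Hajduk and Tralle \cite{HT} in
dimensions at least nine, by Mu\~noz and Tralle \cite{MT} in dimension seven, and
by Mu\~noz \cite{Munoz} in dimension five, see also \cite{MR}. One can also fix a
Sasakian manifold and ask whether all of its K-contact forms are Sasakian. For
many $5$--manifolds with $b_2>0$, circle bundles over non-complex symplectic
$4$--manifolds show that they are not. Neither method applies to the sphere, since
the orbit space of a locally free circle action on $S^5$ has the rational
homology of $\CP^2$.

\smallskip
\noindent\emph{K-contact forms on the sphere.} Our main result answers the
question for $S^5$. For an integer $r\ge1$ we set
\[
p_r=27r^2-9r+1,\qquad q_r=9r^2 ,
\]
so that $p_r=19,\,91,\,217,\ldots$ for $r=1,2,3,\ldots$.

\begin{theorem}\label{thm:main}
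For every $r\ge2$ there is a K-contact form $\eta_r$ on $S^5$ with the following
properties.
\begin{enumerate}
\item The Reeb flow of $\eta_r$ is a circle action which is free away from one
orbit. The isotropy group of this orbit is $\Z/p_r$.
\item The Reeb foliation of $\eta_r$ has no transverse complex structure. In
particular, it is not diffeomorphic to the Reeb foliation of any Sasakian form,
and $\eta_r$ is not Sasakian.
\end{enumerate}
\end{theorem}

We know of no earlier non-Sasakian K-contact form on $S^5$. The known results
leave little room for simpler examples. The closure of a K-contact Reeb flow on a
closed $5$--manifold is a torus of dimension at most three, and the form is
Sasakian if this dimension is two, by Nozawa \cite{Nozawa}, or three, by Boyer and
Galicki \cite{BGtoric}. So the flow has to be a circle action. If the action is
free, then by Taubes \cite{TaubesGr} a non-Sasakian example would yield a
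symplectic manifold homeomorphic but not diffeomorphic to $\CP^2$.
Theorem~\ref{thm:main} concerns the forms $\eta_r$ and their Reeb foliations. We do
not decide whether $\ker\eta_r$ is defined by some other contact form which is
Sasakian.

\smallskip
\noindent\emph{Symplectic homology planes.} Koll\'ar \cite{Kollar} related circle
actions on $S^5$ to algebraic surfaces with quotient singularities and the Betti
numbers of $\CP^2$. Jo and Park \cite{JP} recently studied the symplectic
orbifolds with these Betti numbers, and asked how much of the algebraic theory
holds for them. Theorem~\ref{thm:main} is deduced from the following examples.

\begin{theorem}\label{thm:orbifold}
For every $r\ge1$ there is a closed symplectic $4$--orbifold $X_r$ such that the
following hold.
\begin{enumerate}
\item $X_r$ has exactly one singular point, of type $\frac1{p_r}(1,q_r)$. Its
smooth locus is simply connected and has second homology $\Z$.
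\item For $r\ge2$, the smooth orbifold $X_r$ admits no complex structure.
\end{enumerate}
\end{theorem}

\smallskip
\noindent\emph{Exotic circle actions.} The last step in the construction is a
surgery along a torus. The other surgery coefficients give an infinite family in
the smooth category.

\begin{theorem}\label{thm:exotic}
\leavevmode
\begin{enumerate}
\item The lens space $L(19,9)$, suitably oriented, bounds infinitely many compact,
simply connected, smooth $4$--manifolds with $b_2=1$ which are homeomorphic but
pairwise non-diffeomorphic.
\item There are infinitely many smooth circle actions on $S^5$, each free away
from one orbit with isotropy group $\Z/19$, which are topologically conjugate but
pairwise not smoothly conjugate.
\end{enumerate}
\end{theorem}

For comparison, Akhmedov and Park \cite{AP} recently obtained exotic copies of
$\CP^2$, and hence exotic free circle actions on $S^5$, assuming an announced
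computation of skein lasagna modules. Their manifolds are not symplectic, and
they leave open whether infinitely many of them are distinct.

\smallskip
\noindent\emph{The construction.} We start from a rational surface containing a
linear chain $D$ of spheres and two nodal spheres $C_1,C_2$ of square $-1$. These
are mutually disjoint and span a sublattice of corank one. The boundary of a
neighborhood of $C_i$ is a torus bundle $Y$ whose monodromy has trace three. We
replace the two neighborhoods by a single copy of $Y\times[0,1]$. This creates a
loop, which lies on a Lagrangian torus and can be killed by Luttinger surgery
\cite{Luttinger,ADK}. Finally we contract $D$. In the resulting manifold the
canonical class is a nonnegative combination of spheres. A complex structure on
$X_r$, $r\ge2$, would force all of these to be effective, which is impossible since
$b_2^+=1$.

Several ingredients come from earlier work. Chains of spheres in blown-up
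elliptic fibrations are familiar from rational blowdown constructions such as
\cite{Park}. The symplectic structure on $Y\times[0,1]$ is that of Geiges
\cite{Geiges} and Mitsumatsu \cite{Mitsumatsu}, which we write in action-angle
coordinates in order to use the toric cut-and-paste methods of Symington
\cite{Symington}. Killing first homology by torus surgery, and varying the
coefficient, is the reverse engineering of Fintushel, Park and Stern \cite{FPS}.

\smallskip
\noindent\emph{Outline.} In Section~\ref{sec:rational} we construct the rational
surface and a Lagrangian annulus joining $C_1$ to $C_2$, and we compute the
fundamental group of the complement. In Section~\ref{sec:neck} we insert the neck
and perform the surgery. Theorem~\ref{thm:orbifold} is proved in
Section~\ref{sec:orbifold}, and Theorems~\ref{thm:main} and~\ref{thm:exotic} in
Section~\ref{sec:actions}.

\section{A rational surface with a Lagrangian annulus}\label{sec:rational}

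\subsection{The elliptic fibration}

Let $f\colon R_0\to\C\cup\{\infty\}$ be the rational elliptic surface defined by the
pencil of cubics
\[
x^2y+y^2z+z^2x=t\,xyz .
\]
It has a section $\sigma$ and four singular fibers \cite{Beauville}. The fiber over
$\infty$ is of type $I_9$. The other three are irreducible with one node, and lie
over $t_j=3\zeta^j$, $j=0,1,2$, where $\zeta=e^{2\pi i/3}$. Let $F_0$ be the fiber
over $0$. We denote by $v_j\in H_1(F_0;\Z)$ the vanishing cycle along the segment
$[0,t_j]$, and by $v_\infty$ the common class of the nine vanishing cycles along
the positive imaginary axis. These are primitive classes, defined up to sign.

\begin{lemma}\label{lem:cycles}
We have $v_0\cdot v_\infty=\pm1$, and there is a class $\gamma\in H_1(F_0;\Z)$ with
$\lvert\gamma\cdot v_1\rvert=\lvert\gamma\cdot v_2\rvert=1$.
\end{lemma}

\begin{proof}
The automorphism $\rho(x:y:z)=(x:\zeta y:\zeta^2z)$ satisfies $f\circ\rho=\zeta f$,
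so we may take $v_j=\rho_*^jv_0$. It acts on $F_0$ with order three and with a
fixed point. Hence $\rho_*$ has no real eigenvector, and
$\delta=v_0\cdot v_1=v_1\cdot v_2=v_2\cdot v_0$ is nonzero.

Let $\tau_j$ be the transvection along $v_j$. The product of $\tau_0,\tau_1,\tau_2$
has trace $2-3\delta^2\pm\delta^3$. In the appropriate order it is conjugate to
$\tau_\infty^{-9}$, which has trace $2$. Hence $\lvert\delta\rvert=3$. The four paths
leave $0$ in the cyclic order $t_0,\infty,t_1,t_2$, so $\tau_1\tau_2$ and
$\tau_0\tau_\infty^9$ have the same trace. This reads
$2-9=2-9(v_0\cdot v_\infty)^2$, which proves the first statement.

Since $v_1,v_2$ are primitive and $v_1\cdot v_2=\pm3$, there is a basis in which
$v_1=(1,0)$ and $v_2=(\pm1,3)$. We take $\gamma=(0,1)$.
\end{proof}

\subsection{The chain}\label{subsec:chain}

Fix $r\ge1$. We blow up the two points where $\sigma$ meets the fibers over $t_1$
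and $t_2$. The fiber over $t_i$, $i=1,2$, becomes $C_i+e_i$, where $e_i$ is the
exceptional curve and $C_i$ is a nodal rational curve with $C_i^2=-1$. The proper
transform $S$ of $\sigma$ is disjoint from $C_1\cup C_2$, and $S^2=-3$.

Let $w_0,\ldots,w_8$ be the components of the fiber over $\infty$ in cyclic order,
where $w_0$ meets $S$. If $r=1$, we make no further blow-ups and set
$D=S\cup w_0\cup\cdots\cup w_7$. If $r\ge2$, we blow up $r-1$ more times, first at
$w_0\cap w_8$ and then each time at the point where the newest exceptional curve
meets the proper transform of $w_0$. Let $E$ be the last exceptional curve, and
let $D$ be the union of $S$ and all components of the fiber over $\infty$ other
than $E$.

In both cases we call the resulting surface $R$, and we keep the notation $f$ for
its fibration and $w_j$ for the proper transforms. Its Euler characteristic is
$\chi(R)=r+13$. The curve $D$ is a linear chain of $r+8$ spheres, starting with $S$.
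The negatives of their self-intersections are
\[
(3,2^8)\quad\text{for }r=1,\qquad (3,\,r+1,\,2^7,\,3,\,2^{r-2})\quad\text{for }r\ge2,
\]
where exponents denote repetition. Deleting the first three spheres leaves a chain
of determinant $8r-1$, in absolute value, and deleting the first two leaves one of
determinant $9r-1$. Since
\[
(r+1)(9r-1)-(8r-1)=q_r,\qquad 3q_r-(9r-1)=p_r,
\]
$D$ is the resolution chain of the singularity $\frac1{p_r}(1,q_r)$.

\subsection{The annulus}

By a \emph{nodal sphere} in a symplectic $4$--manifold we mean the image $C$ of a
symplectic immersion of $S^2$ with a single double point, which is transverse and
positive. A compact Lagrangian surface $L$ with corners is \emph{attached to $C$}
if the following hold.
\begin{enumerate}
\item[(a)] $\ell=L\cap C$ is a component of $\partial L$, and it is the image of an
embedded arc in $S^2$ joining the two preimages of the node.
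\item[(b)] Near the node there are Darboux coordinates $z_1,z_2\in\C$ in which
$C=\{z_1z_2=0\}$ and $L=\{z_1,z_2\in\R_{\ge0}\}$.
\item[(c)] At the other points of $\ell$ there are no corners, and
$TL\cap TC=T\ell$.
\end{enumerate}
Let $c\subset\C$ be the segment $[t_1,t_2]$. It is disjoint from $[0,t_0]$ and from
the imaginary axis.

\begin{proposition}\label{prop:annulus}
There are a symplectic form $\omega$ on $R$ and a Lagrangian annulus
$L\subset R\setminus D$ such that the following hold.
\begin{enumerate}
\item $\omega$ is positive on $C_1$, $C_2$ and the components of $D$, and the
latter meet $\omega$--orthogonally.
\item $L$ is attached to $C_1$ and $C_2$ along its boundary components
$\ell_1,\ell_2$.
\item $f(L)=c$. The annulus meets the fiber over $t_i$ in $\ell_i$, and the fiber
over each interior point of $c$ in a nonseparating simple closed curve.
\end{enumerate}
\end{proposition}

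\begin{proof}
A K\"ahler form can be modified in a holomorphic coordinate ball so that it becomes
a multiple of the standard form near the center \cite[Lemma~1.7]{Seidel}. Hence $R$
has a K\"ahler form $\omega_0$ for which the components of $D$ meet orthogonally,
and for which the node of $C_i$ has holomorphic Darboux coordinates with
$f=t_i+\epsilon_iz_1z_2$, where $\epsilon_i\in\C^*$ points from $t_i$ into $c$.

We first construct $L$ as a smooth annulus. Choose a loop
$\ell_i\subset C_i\setminus e_i$ as in (a) which follows the two positive real axes
near the node. In the chart, symplectic parallel transport along $c$ is in the
direction $(\bar z_2,\bar z_1)$, which is tangent to the positive real quadrant.
Therefore the transport of $\ell_i$ for a short time, together with a piece of this
quadrant, is an $\omega_0$--Lagrangian collar. It is disjoint from $S$ and satisfies
(a)--(c).

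This collar meets the nearby fibers over $c$ in simple closed curves which cross
the vanishing cycle once. Applying to $\ell_i$ a Dehn twist of the cylinder
$C_i\setminus\{\text{node}\}$, supported away from $e_i$, changes the class of these
curves by $\pm v_i$. Here we identify the homology groups of the regular fibers over
the triangle with vertices $0,t_1,t_2$. By Lemma~\ref{lem:cycles} we can arrange
that the class is $\pm\gamma$ for both $i$. Nonseparating simple closed curves in a
once-punctured torus are isotopic if their classes agree up to sign. So the two
collars extend to a smooth annulus $L$, disjoint from $S$, which satisfies (3) and
is a circle bundle over the interior of $c$. The form $\omega_0|_L$ has compact
support in the interior of $L$.

Next we correct the form. Let $\Delta$ be a small disk around $t_1$. The group
$H_1(f^{-1}(\Delta);\Z)\cong\Z$ is generated by $\ell_1$, so there is a closed
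$1$--form $\vartheta$ on $f^{-1}(\Delta)$ with period $1$ on $\ell_1$. Let $b$ be a
function with compact support in $\Delta$ which equals $1$ near $t_1$. The closed
form $d(b\circ f)\wedge\vartheta$ vanishes on the fibers and has integral $\pm1$
over $L$. Adding a multiple of it to $\omega_0$, we obtain a closed form $\omega_1$
with $\int_L\omega_1=0$. Hence $\omega_1|_L=d\alpha$, where $\alpha$ has compact
support in the interior of $L$.

Trivialize $f$ over a thin open rectangle $B$ of regular values containing
$f(\operatorname{supp}\alpha)$, with fiber coordinates $\varphi,\psi\in\R/\Z$, in such a
way that $L$ is given by $\psi=0$ over $B\cap c$. Let $s$ be a real affine function
on $\C$ which parametrizes $c$. After subtracting the differential of a compactly
supported function, we may assume that
\[
\alpha=h(s,\varphi)\,ds+g(s)\,d\varphi .
\]
Extend $h$ to a compactly supported function on $f^{-1}(B)$ and $g$ to a compactly
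supported function on $B$. The same formula extends $\alpha$ to $R$, and
$d\alpha=dh\wedge ds+dg\wedge d\varphi$ vanishes on the fibers. Thus
$\omega_2=\omega_1-d\alpha$ is closed, vanishes on $L$, and agrees with $\omega_0$
on every fiber. Moreover $\omega_2=\omega_0$ outside $f^{-1}(\Theta)$, for a compact
set $\Theta$ of regular values.

Finally, let $\beta\ge0$ be a $2$--form on $\C$ which is positive on $\Theta$ and has
compact support in the set of regular values. Set $\omega=\omega_2+Kf^*\beta$ with
$K>0$. Outside $f^{-1}(\Theta)$ this form is K\"ahler. On $f^{-1}(\Theta)$ we have
$\omega^2=\omega_2^2+2K\,\omega_2\wedge f^*\beta>0$ for large $K$. For large $K$ it is
also positive on $S$. It vanishes on $L$ because $f(L)$ is one-dimensional, and it
equals $\omega_0$ near the singular fibers.
\end{proof}

\subsection{The fundamental group of the complement}

\begin{proposition}\label{prop:pi1}
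The manifold $\Omega=R\setminus(D\cup C_1\cup C_2\cup L)$ is simply connected.
\end{proposition}

\begin{proof}
Let $U$ be obtained from $\Omega$ by deleting the fibers over $t_1,t_2,\infty$ and
the node over $t_0$. We have deleted a set of codimension two, so
$\pi_1(U)\to\pi_1(\Omega)$ is onto. The map $f\colon U\to\C\setminus\{t_1,t_2\}$ is a
surjective submersion, and its fibers $U_t$ are connected by
Proposition~\ref{prop:annulus}(3). Over the connected set
$\C\setminus(c\cup\{t_0\})$ it is a bundle of once-punctured tori.

We claim that $\pi_1(U_0)\to\pi_1(\Omega)$ is trivial. The thimble over $[0,t_0]$
can be chosen to miss $S$, and then it lies in $\Omega$. Killing a nonseparating
simple closed curve in the fundamental group of a once-punctured torus leaves an
infinite cyclic group. So our homomorphism factors through
$H_1(F_0;\Z)/\langle v_0\rangle$, which is generated by $v_\infty$ according to
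Lemma~\ref{lem:cycles}. In particular the loop around the puncture, which is a
meridian of $S$, is null-homotopic in $\Omega$.

Let $N$ be a small plumbing neighborhood of $D$. Since $S$ is an end of the linear
chain $D$, its meridian generates the cyclic group $\pi_1(N\setminus D)$. Hence every
loop in $N\setminus D$ is null-homotopic in $\Omega$. This applies to the vanishing
cycle of the node $w_0\cap w_1$ in a nearby fiber. Transporting it along the
imaginary axis, we obtain a curve in $U_0$ of class $\pm v_\infty$ which is
null-homotopic in $\Omega$. This proves the claim.

A loop in a fiber of a submersion can be pushed into all nearby fibers. It follows
that $\pi_1(U_t)\to\pi_1(\Omega)$ is trivial for every $t$, that is, the universal
covering of $\Omega$ is trivial over every $U_t$. Since $f|_U$ has connected fibers
and local sections through every point, the restriction of this covering to $U$ is
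pulled back from a covering of $\C\setminus\{t_1,t_2\}$. A meridian of $e_i$ lies in
$U$, bounds a disk in $\Omega$, and projects to a small loop going once around
$t_i$. Hence the covering of $\C\setminus\{t_1,t_2\}$ is trivial. So the surjection
$\pi_1(U)\to\pi_1(\Omega)$ is trivial.
\end{proof}

\section{Joining the nodal curves}\label{sec:neck}

\subsection{The toric model}

Let $V$ be the two-dimensional vector space of real sequences $(x_j)_{j\in\Z}$ with
\begin{equation}\label{eq:rec}
x_{j-1}+x_{j+1}=3x_j .
\end{equation}
The linear functions $x_j$ generate a lattice $\Lambda\subset V^*$, and any two
consecutive ones form a basis of it. Let $G=V^*/\Lambda$, with coordinates
$\theta_0,\theta_1\in\R/\Z$ in the basis $x_0,x_1$. We equip $V\times G$ with the form
$dx_0\wedge d\theta_0+dx_1\wedge d\theta_1$. Every linear automorphism of $V$ which
preserves $\Lambda$ induces a symplectomorphism of $V\times G$, and this preserves the
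Lagrangian zero section $V\times\{0\}$. An example is the shift $\Phi(x)_j=x_{j+1}$.

For $a>0$ consider the $\Phi$--invariant convex polygon
\[
P_a=\{x\in V: x_j\ge a\text{ for all }j\}.
\]
Its vertices are the shifts of the sequence $(\ldots,5a,2a,a,a,2a,5a,\ldots)$, and its
$j$-th edge is $\{x_j=a,\ a\le x_{j+1}\le2a\}$. Collapsing in $P_a\times G$ the circle
generated by $x_j\in\Lambda$ over the $j$-th edge gives a smooth toric symplectic
manifold. Over each edge lies a sphere of area $a$, which has self-intersection $-3$
by \eqref{eq:rec}.

Let $Q_a$ be the quotient of this toric manifold by $\langle\Phi\rangle$. The spheres
project to a single nodal sphere $\Gamma_a\subset Q_a$ of area $a$, with
$\Gamma_a^2=-3+2=-1$. The zero section projects to a Lagrangian half-open annulus
$A_a$. It satisfies (a)--(c) along $\Gamma_a$, with the Darboux coordinates
\begin{equation}\label{eq:chart}
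z_1=\sqrt{(x_0-a)/\pi}\;e^{2\pi i\theta_0},\qquad
z_2=\sqrt{(x_1-a)/\pi}\;e^{2\pi i\theta_1}.
\end{equation}

\begin{lemma}\label{lem:normal}
Let $C$ be a nodal sphere of area $a$ with $C^2=-1$, and let $L$ be a Lagrangian
surface attached to $C$. Fix coordinates as in \textup{(b)}. Then there is a
symplectomorphism from a neighborhood of $C$ to a neighborhood of $\Gamma_a$ which
takes $C$ to $\Gamma_a$, takes $L$ to $A_a$, and identifies the given coordinates
with \eqref{eq:chart} near the node.
\end{lemma}

\begin{proof}
The coordinates identify the normalizations of $C$ and $\Gamma_a$ near the preimages
of the nodes. Extend this to an area-preserving identification of disk neighborhoods
of the two arcs in (a), taking one arc to the other. The complementary disks have
the same area, so by Moser's theorem it extends to an area-preserving diffeomorphism
of the spheres.

Let $\nu$ be the symplectic normal bundle of $C$. Since $L$ is Lagrangian, (c) gives
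$TL=T\ell\oplus(TL\cap\nu)$ along $\ell$. So the inward direction of $L$ determines a
field of rays in $\nu$ along the arc, and the same holds for $A_a$. Over a disk
neighborhood of the arc, choose a symplectic isomorphism of the normal bundles which
matches these rays and is given by the coordinates near the two ends. It extends
over the sphere because both bundles have degree $-3$. The symplectic neighborhood
theorem, applied relative to a neighborhood of the node, now gives a
symplectomorphism of neighborhoods with this derivative along $C$. We may therefore
assume that $C=\Gamma_a$, that $L=A_a$ near the node, and that $L$ and $A_a$ have the
same boundary $\ell$ and the same tangent half-planes along it.

Along $\Gamma_a\setminus\{\text{node}\}$ we use the Darboux coordinates
$x=x_1\in(a,2a)$, $\theta=\theta_1$ and $u+iv=z_1$. In these coordinates
$\Gamma_a=\{u=v=0\}$ and $A_a=\{\theta=v=0,\ u\ge0\}$. Near $\ell$, the Lagrangian $L$ is
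a graph
\[
\theta=\partial_xk,\qquad v=\partial_uk,\qquad u\ge0,
\]
where the function $k(x,u)$ and its differential vanish along $u=0$, and $k=0$ for $x$
near $a$ or $2a$. Extend $k$ smoothly to small negative $u$, keeping the last property.
The map
\[
(x,\theta,u,v)\longmapsto(x,\ \theta-\partial_xk,\ u,\ v-\partial_uk)
\]
is symplectic, fixes $\Gamma_a$ pointwise, extends by the identity over a neighborhood
of the node, and takes $L$ to $A_a$.
\end{proof}

\subsection{The neck}

Let $\varepsilon=(3+\sqrt5)/2$. Writing $x_j=y_+\varepsilon^j+y_-\varepsilon^{-j}$
defines coordinates $y_\pm$ on $V$ in which
$\Phi(y_+,y_-)=(\varepsilon y_+,\varepsilon^{-1}y_-)$. The polygon $P_a$ lies in the
quadrant $\{y_+>0,\ y_->0\}$, and it meets each line $\{y_-=\text{const}>0\}$ in a
closed half-line.

The map $\Psi=1-\Phi$ is integral and has determinant
$(1-\varepsilon)(1-\varepsilon^{-1})=-1$, so it preserves $\Lambda$. It commutes with
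$\Phi$, changes the sign of $y_+$ and preserves the sign of $y_-$. Hence, for any
$a_1,a_2>0$, the polygons $P_{a_1}$ and $\Psi(P_{a_2})$ are disjoint subsets of the
half-plane $H=\{y_->0\}$. The group $\langle\Phi\rangle$ acts freely and properly on
$H$, and we set
\[
\N=(H\times G)/\langle\Phi\rangle .
\]
This symplectic manifold is a torus bundle over the open annulus
$H/\langle\Phi\rangle$, and its zero section $A$ is Lagrangian. The parts of $\N$ over
the interiors of the two polygons are identified with $Q_{a_1}\setminus\Gamma_{a_1}$
and, by means of $\Psi$, with $Q_{a_2}\setminus\Gamma_{a_2}$. These identifications
match the zero sections. The rest of $\N$ is a compact set $\N_0$ lying over a closed
annulus. Topologically $\N_0=Y\times[0,1]$, where $Y$ is a torus bundle over the
circle, and $A\cap\N_0$ is the product of a section of $Y$ with $[0,1]$.

Let $a_i$ be the area of $C_i\subset R$. By Lemma~\ref{lem:normal} we identify a
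neighborhood $\mathcal U_i$ of $C_i$ with the part of $Q_{a_i}$ over a thin invariant
collar of $\partial P_{a_i}$. We choose $\mathcal U_1,\mathcal U_2$ disjoint from each
other and from $S$, and lying over small disks around $t_1,t_2$. The sets
$\mathcal U_i\setminus C_i$ are then the two outer collars of $\N_0$ in $\N$. Let $\N'$
be the union of $\N_0$ with these collars. Gluing along them gives a closed
symplectic manifold
\[
M=\bigl(R\setminus(C_1\cup C_2)\bigr)\cup\N',\qquad \chi(M)=\chi(R)-2=r+11 .
\]

The interior of $L$ and the annulus $A\cap\N'$ fit together to form a closed
Lagrangian surface $T\subset M\setminus D$, which is a torus or a Klein bottle.
Interchanging the coordinates $z_1,z_2$ at the node of $C_2$ before applying
Lemma~\ref{lem:normal} reverses the direction in which $\ell_2$ is identified with
$\partial A_{a_2}$. We make the choice for which $T$ is a torus.

Let $\mu$ be a meridian of $T$. Let $\lambda$ be the Lagrangian push-off of a simple
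closed curve on $T$ which passes once through $\N_0$.

\begin{lemma}\label{lem:exterior}
The group $\pi_1(M\setminus(D\cup T))$ is infinite cyclic. It is generated by
$\lambda$, and $\mu$ is trivial in it.
\end{lemma}

\begin{proof}
The space is the union of $\Omega$ and $\N'\setminus A$. So it is homotopy equivalent
to $\Omega$ with a cylinder $Y^\circ\times[0,1]$ attached along both ends, where
$Y^\circ$ is the complement of a section in $Y$. Since $Y^\circ$ is connected and
$\Omega$ is simply connected by Proposition~\ref{prop:pi1}, the Seifert--van Kampen
theorem shows that the group is $\Z$. An isomorphism is given by the intersection
number with $Y\times\{\frac12\}$, which is $\pm1$ for $\lambda$ and $0$ for $\mu$.
\end{proof}

\subsection{The surgery}

For $n\in\Z$, let $Z_r(n)$ be obtained from $M$ by removing a small tubular
neighborhood of $T$ and gluing in $T^2\times D^2$ so that the class $\lambda+n\mu$
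bounds a disk. Let $W_r(n)\subset Z_r(n)$ be the complement of an open plumbing
neighborhood of $D$. Its boundary is the lens space $L(p_r,q_r)$, up to orientation.
We write $Z_r=Z_r(1)$ and $W_r=W_r(1)$.

\begin{proposition}\label{prop:Z}
\leavevmode
\begin{enumerate}
\item For every $n$, the manifolds $W_r(n)$ and $Z_r(n)$ are simply connected, and
$H_2(W_r(n);\Z)\cong\Z$. The components of $D$ span a primitive sublattice of
corank one in $H_2(Z_r(n);\Z)$.
\item $Z_r$ has a symplectic form which agrees with $\omega$ near $D$. Moreover
$b_2^+(Z_r)=1$, and $2\chi(Z_r)+3\operatorname{sign}(Z_r)=1-r$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:exterior} the curve $\lambda+n\mu$ generates
$\pi_1(M\setminus(D\cup T))$. So $W_r(n)$ is simply connected, and hence so is
$Z_r(n)$. Torus surgery preserves the Euler characteristic, which gives
$b_2(Z_r(n))=r+9$. The chain $D$ spans a negative definite lattice of rank $r+8$. This
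lattice is primitive because $H_1(W_r(n);\Z)=0$, and $H_2(W_r(n);\Z)$ is its
orthogonal complement. This proves (1).

The surgery with new meridian $\mu+\lambda$ is a Luttinger surgery. It produces a
symplectic form which is unchanged outside a small neighborhood of $T$
\cite[\S2.1]{ADK}. In particular $b_2^+(Z_r)\ge1$. Hence $b_2^+(Z_r)=1$ and
$b_2^-(Z_r)=r+8$, which gives the last formula.
\end{proof}

\section{Symplectic orbifolds without complex structures}\label{sec:orbifold}

\subsection{Contracting the chain}\label{subsec:contract}

A neighborhood of a chain of symplectic spheres which meet orthogonally is
determined by their areas and self-intersections, and it has a toric model
\cite{Symington}. Thus $D\subset Z_r$ has a toric neighborhood $N$. Its moment image
is a neighborhood of the compact edges in the polygon obtained by truncating the
moment cone of $\frac1{p_r}(1,q_r)$. Adding the truncated tip of the cone to this
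image gives the moment image of an invariant neighborhood $N^c$ of the singular point
of $\C^2/(\Z/p_r)$. The spaces $N$ and $N^c$ agree near their boundaries, so
\[
X_r=(Z_r\setminus\operatorname{int}N)\cup N^c
\]
is a closed symplectic orbifold. Its smooth locus is diffeomorphic to the interior
of $W_r$.

Resolve $N^c$ minimally, using the standard complex structure of $\C^2$. The result is
a $T^2$--manifold with the same orbit space and the same oriented isotropy circles as
$N$. So it is equivariantly diffeomorphic to $N$ relative to the boundary. Hence this
resolution turns $X_r$ back into the smooth manifold $Z_r$, and the exceptional curves
are the components of $D$ with their given orientations.

\subsection{The canonical class}

Let $r\ge2$. The preimage under $f$ of a small disk around $\infty$ was not changed in
the passage from $R$ to $Z_r$. Let $F$ be a regular fiber in it, and let $\Xi$ be the
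sum of the total transforms of the $r-1$ exceptional curves over $\infty$. We identify
$H_2(Z_r;\Z)$ with $H^2(Z_r;\Z)$ and set
\[
\kappa=[F]+[\Xi].
\]
Both $[F]$ and $[\Xi]$ are nonnegative combinations of components of the fiber over
$\infty$. Therefore
\begin{equation}\label{eq:effective}
\kappa\ \text{is a nonnegative integral combination of $E$ and the components of $D$.}
\end{equation}

Since $F^2=F\cdot\Xi=0$, we have $\kappa^2=\Xi^2=1-r$. The canonical class of $R$ is
$-F+e_1+e_2+\Xi$. So $\kappa$ satisfies the adjunction formula
$\kappa\cdot\Sigma=-2-\Sigma^2$ for every component $\Sigma$ of the fiber over
$\infty$. In particular $\kappa\cdot E=-1$. The formula also holds for $\Sigma=S$, since
$\kappa\cdot S=F\cdot S=1$.

\begin{lemma}\label{lem:canonical}
Let $K\in H^2(Z_r;\Z)$ satisfy $K^2=1-r$, and $K\cdot\Sigma=-2-\Sigma^2$ for every
component $\Sigma$ of $D$. Then $K=\kappa$.
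\end{lemma}

\begin{proof}
Let $\langle D\rangle$ be the lattice spanned by the components of $D$. The classes $K$
and $\kappa$ have the same orthogonal projection $-\Delta$ to
$\langle D\rangle\otimes\Q$. Their projections to the one-dimensional orthogonal
complement have the same square, so they agree up to sign. Hence either $K=\kappa$ or
$K+\kappa=-2\Delta$.

In the second case $2\Delta\in\langle D\rangle$, because $\langle D\rangle$ is primitive.
Also $p_r\Delta\in\langle D\rangle$ by Cramer's rule, and $p_r=9r(3r-1)+1$ is odd. So
$\Delta$ has integer coefficients. These coefficients are the negatives of the
discrepancies of the minimal resolution of a cyclic quotient singularity, and so they
lie in $[0,1)$. Hence $\Delta=0$, which contradicts $K\cdot S=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:orbifold}}

Part (1) follows from Proposition~\ref{prop:Z} and Section~\ref{subsec:contract}.

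For (2), let $r\ge2$ and suppose that $J$ is a complex structure on the orbifold $X_r$.
Let $Z'$ be the minimal resolution of $(X_r,J)$. It is a simply connected compact
complex surface. Hence it is K\"ahler, and $b_2^+(Z')=2p_g(Z')+1$
\cite[Chapter~IV]{BHPV}. The exceptional curves span a negative definite lattice, and
$W_r$ is positive definite by Proposition~\ref{prop:Z}(2). Since $b_2^+(Z')>0$, it
follows that $J$ induces the symplectic orientation of $X_r$.

We next identify $Z'$ with $Z_r$. In the orbifold chart, $J(0)$ commutes with the action
of $\Z/p_r$ on $\C\oplus\C$. Since $1<q_r<p_r-1$, the two summands are non-isomorphic
irreducible real representations. So $J(0)$ is multiplication by $\pm i$ on each of
them. The two signs agree because of the orientation, and after replacing $J$ by $-J$
if necessary we may assume that $J(0)=i$. By averaging we obtain an equivariant
$J$--holomorphic chart whose derivative at $0$ is the identity. Interpolating between
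this chart and the identity in a small ball gives a diffeomorphism of $X_r$, after
which $J$ is standard near the singular point. By Section~\ref{subsec:contract}, $Z'$ is
then the smooth manifold $Z_r$, with a complex structure for which the oriented
components of $D$ are holomorphic curves.

The canonical class $K$ of $Z'$ satisfies the adjunction formula on these curves, and
$K^2=1-r$ by Proposition~\ref{prop:Z}(2). Lemma~\ref{lem:canonical} gives $K=\kappa$.
So $E$ is a smoothly embedded sphere in $Z'$ with $E^2=K\cdot E=-1$.

By a theorem of Li and Liu \cite[Theorem~A]{LL}, in a closed symplectic $4$--manifold
with $b_2^+=1$ the class of a smoothly embedded sphere with $E^2=K\cdot E=-1$ is
represented by an embedded symplectic sphere. We apply this to a K\"ahler form on $Z'$.
The class of a symplectic $(-1)$--sphere has a pseudoholomorphic representative for a
generic tame almost complex structure \cite{McDuff}. By Gromov compactness it has a
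possibly reducible one for every tame structure. Hence $[E]$ is the class of an
effective divisor on $Z'$.

By \eqref{eq:effective}, $K$ is now the class of an effective divisor. As $Z'$ is simply
connected, a holomorphic line bundle on it is determined by its first Chern class. So
$p_g(Z')\ge1$ and $b_2^+(Z')\ge3$, contradicting Proposition~\ref{prop:Z}(2). \qed

\section{Circle actions on the $5$--sphere}\label{sec:actions}

We use the following special case of the correspondence between $4$--manifolds with
lens space boundary and circle actions, see \cite[\S2]{Kollar}. We include the short
proof.

\begin{lemma}\label{lem:sphere}
Let $W$ be a compact simply connected smooth $4$--manifold with $H_2(W;\Z)\cong\Z$,
whose boundary is a lens space $S^3/(\Z/p)$. Then the orbifold $X=W\cup B^4/(\Z/p)$ is
the orbit space of a smooth circle action on $S^5$. The action is free away from one
orbit, which has isotropy group $\Z/p$.
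\end{lemma}

\begin{proof}
Let $P_W\to W$ be the principal circle bundle whose Euler class is a chosen generator of
$H^2(W;\Z)$. The connecting map $\pi_2(W)\to\pi_1(S^1)$ is an isomorphism, so $P_W$ is
$2$--connected. Since $H^3(W,\partial W;\Z)\cong H_1(W;\Z)=0$, the Euler class restricts
to a generator of $H^2(\partial W;\Z)\cong\Z/p$. Hence
$\partial P_W=S^1\times_{\Z/p}S^3$ for a faithful character of $\Z/p$. The closed manifold
\[
P=P_W\cup\bigl(S^1\times_{\Z/p}B^4\bigr)
\]
carries a circle action with the required orbit space and isotropy. It is
$2$--connected, because the exceptional orbit has codimension four. By Smale
\cite{Smale} it is diffeomorphic to $S^5$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Apply Lemma~\ref{lem:sphere} to $W_r$, and let $\Pi\colon S^5\to X_r$ be the quotient
map and $\xi$ the generator of the action. We follow the Boothby--Wang construction.
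Choose an invariant $1$--form $\alpha$ with $\alpha(\xi)=1$. Then $d\alpha$ is the pullback
of a closed orbifold $2$--form which represents the Euler class up to a nonzero factor.
This class is nonzero in $H^2(X_r;\R)\cong\R$, so it is a nonzero multiple of the class of
the symplectic form $\omega_X$ of $X_r$. Adding to $\alpha$ the pullback of a $1$--form, we
obtain an invariant form $\eta_r$ with
\[
\eta_r(\xi)=1,\qquad d\eta_r=m\,\Pi^*\omega_X,\qquad m\in\R\setminus\{0\}.
\]
It is a contact form with Reeb field $\xi$. An almost complex structure on $X_r$
compatible with $m\,\omega_X$ lifts to an invariant compatible complex structure on
$\ker\eta_r$. So $\eta_r$ is K-contact, and (1) holds.

A transverse complex structure on the Reeb foliation is a complex structure on its leaf
space, the orbifold $X_r$. For $r\ge2$ there is none, by Theorem~\ref{thm:orbifold}(2).
The Reeb foliation of a Sasakian form has a transverse complex structure, so (2)
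follows. \qed

\subsection{Proof of Theorem~\ref{thm:exotic}}

Let $r=1$. We use the following consequence of the Morgan--Mrowka--Szab\'o formula, due to
Fintushel, Park and Stern \cite[Theorem~1]{FPS}. Let $T'$ be a null-homologous torus with
meridian $\mu'$ in a closed oriented $4$--manifold. Let $\lambda'$ be a push-off of an
essential simple loop on $T'$ which is null-homologous in the exterior. Suppose that the
filling of the exterior along $\lambda'$, with core torus $T_0$, has a Seiberg--Witten
basic class $k$ such that
\begin{equation}\label{eq:SW}
\sum_{i\in\Z}SW\bigl(k+2i[T_0]\bigr)\ne0 .
\end{equation}
Then the fillings along $\mu'+n\lambda'$, $n\in\Z$, represent infinitely many
diffeomorphism types.

We take for $T'$ the core of the surgery torus in $Z_1$, so that $\mu'=\lambda+\mu$, and we
take $\lambda'=\mu$. By Lemma~\ref{lem:exterior} and its proof, $H_1(M\setminus T;\Z)$ is
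infinite cyclic, generated by $\lambda$, and $\mu$ vanishes in it. Thus $\lambda'$ is
null-homologous in the exterior. Since $\mu'$ has infinite order there, $T'$ has zero
intersection number with every class in $H_2(Z_1;\Z)$. As $Z_1$ is simply connected, $T'$
is null-homologous.

The filling along $\lambda'$ is $M$, with core torus $T$. The manifold $M$ is symplectic
and $H_1(M;\Z)\cong\Z$. Since $1-b_1+b_2^+$ is even, we have $b_2^+(M)\ge2$. Let $K$ be its
canonical class. By Taubes \cite{Taubes1,Taubes2}, $SW(K)=\pm1$, and a basic class with the
same symplectic area as $K$ equals $\pm K$. All the classes $K+2i[T]$ have this area, because
$T$ is Lagrangian. None of them equals $-K$, since $K\cdot S=1$ and $T\cdot S=0$. They are
pairwise distinct, since $T$ meets a torus fiber of $\N_0$ transversely in one point. Hence
the sum \eqref{eq:SW} equals $\pm1$ for $k=K$, and the manifolds $Z_1(n)$ represent infinitely
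many diffeomorphism types.

The manifold $Z_1(n)$ is the union of $W_1(n)$ and a fixed plumbing, and the mapping class
group of a lens space is finite \cite{Bonahon}. So the manifolds $W_1(n)$ also represent
infinitely many diffeomorphism types. By Proposition~\ref{prop:Z}(1) they are simply connected
with intersection form $\langle\pm19\rangle$. By Boyer \cite{Boyer}, compact simply connected
$4$--manifolds with a given rational homology sphere as boundary and a given intersection form
fall into finitely many homeomorphism types. Passing to an infinite subfamily proves (1).

For (2), fix homeomorphisms from one member of this subfamily to all the others. Apply
Lemma~\ref{lem:sphere} with Euler classes which correspond under them. By the uniqueness of
invariant tubular neighborhoods, a smooth conjugacy between two of the resulting actions gives a
diffeomorphism between the corresponding $4$--manifolds. So the actions are pairwise not smoothly
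conjugate.

On the other hand, each of the chosen homeomorphisms $W\to W'$ lifts to an equivariant
homeomorphism $h\colon P_W\to P_{W'}$. The neighborhoods of the exceptional orbits are the
mapping cylinders of the equivariant projections $\varrho\colon\partial P_W\to S^1/(\Z/19)$ and
$\varrho'\colon\partial P_{W'}\to S^1/(\Z/19)$. The ratio of $\varrho'\circ h$ and $\varrho$
descends to a map from the lens space to a circle, which is null-homotopic. After composing $h$
with a gauge transformation supported in a collar, we may therefore assume that
$\varrho'\circ h=\varrho$. Then $h$ extends over the mapping cylinders to an equivariant
homeomorphism of $S^5$. \qed

\begin{thebibliography}{99}

\bibitem{AP} A. Akhmedov and B. D. Park, \emph{Homotopy four-spheres, projective planes, and circle surgery}, arXiv:2612.08655.

\bibitem{ADK} D. Auroux, S. K. Donaldson and L. Katzarkov, \emph{Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves}, Math. Ann. 326 (2003), 185--203.

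\bibitem{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, second edition, Springer, 2004.

\bibitem{Beauville} A. Beauville, \emph{Les familles stables de courbes elliptiques sur $\mathbf P^1$ admettant quatre fibres singuli\`eres}, C. R. Acad. Sci. Paris 294 (1982), 657--660.

\bibitem{Bonahon} F. Bonahon, \emph{Diff\'eotopies des espaces lenticulaires}, Topology 22 (1983), 305--314.

\bibitem{BGtoric} C. P. Boyer and K. Galicki, \emph{A note on toric contact geometry}, J. Geom. Phys. 35 (2000), 288--298.

\bibitem{BG} C. P. Boyer and K. Galicki, \emph{Sasakian geometry}, Oxford University Press, 2008.

\bibitem{Boyer} S. Boyer, \emph{Simply-connected $4$--manifolds with a given boundary}, Trans. Amer. Math. Soc. 298 (1986), 331--357.

\bibitem{FPS} R. Fintushel, B. D. Park and R. J. Stern, \emph{Reverse engineering small $4$--manifolds}, Algebr. Geom. Topol. 7 (2007), 2103--2116.

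\bibitem{Geiges} H. Geiges, \emph{Examples of symplectic $4$--manifolds with disconnected boundary of contact type}, Bull. London Math. Soc. 27 (1995), 278--280.

\bibitem{HT} B. Hajduk and A. Tralle, \emph{On simply connected K-contact non-Sasakian manifolds}, J. Fixed Point Theory Appl. 16 (2014), 229--241.

\bibitem{JP} W. Jo and J. Park, \emph{Symplectic $\Q$--homology projective planes with rational double points}, arXiv:2611.36352.

\bibitem{Kollar} J. Koll\'ar, \emph{Is there a topological Bogomolov--Miyaoka--Yau inequality?}, Pure Appl. Math. Q. 4 (2008), 203--236.

\bibitem{LL} T.-J. Li and A. Liu, \emph{Symplectic structure on ruled surfaces and a generalized adjunction formula}, Math. Res. Lett. 2 (1995), 453--471.

\bibitem{Luttinger} K. M. Luttinger, \emph{Lagrangian tori in $\R^4$}, J. Differential Geom. 42 (1995), 220--228.

\bibitem{McDuff} D. McDuff, \emph{The structure of rational and ruled symplectic $4$--manifolds}, J. Amer. Math. Soc. 3 (1990), 679--712.

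\bibitem{Mitsumatsu} Y. Mitsumatsu, \emph{Anosov flows and non-Stein symplectic manifolds}, Ann. Inst. Fourier 45 (1995), 1407--1421.

\bibitem{Munoz} V. Mu\~noz, \emph{A Smale--Barden manifold admitting K-contact but not Sasakian structure}, arXiv:2011.05783.

\bibitem{MR} V. Mu\~noz and J. Rojo, \emph{On the construction of K-contact non-Sasakian Smale--Barden manifolds}, arXiv:2606.05824.

\bibitem{MT} V. Mu\~noz and A. Tralle, \emph{Simply connected K-contact and Sasakian manifolds of dimension $7$}, Math. Z. 281 (2015), 457--470.

\bibitem{Nozawa} H. Nozawa, \emph{Five dimensional K-contact manifolds of rank $2$}, arXiv:0907.0208.

\bibitem{Park} J. Park, \emph{Simply connected symplectic $4$--manifolds with $b_2^+=1$ and $c_1^2=2$}, Invent. Math. 159 (2005), 657--667.

\bibitem{Seidel} P. Seidel, \emph{A long exact sequence for symplectic Floer cohomology}, Topology 42 (2003), 1003--1063.

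\bibitem{Smale} S. Smale, \emph{On the structure of $5$--manifolds}, Ann. of Math. 75 (1962), 38--46.

\bibitem{Symington} M. Symington, \emph{Generalized symplectic rational blowdowns}, Algebr. Geom. Topol. 1 (2001), 503--518.

\bibitem{Taubes1} C. H. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994), 809--822.

\bibitem{Taubes2} C. H. Taubes, \emph{More constraints on symplectic forms from Seiberg--Witten invariants}, Math. Res. Lett. 2 (1995), 9--13.

\bibitem{TaubesGr} C. H. Taubes, \emph{$SW\Rightarrow Gr$: from the Seiberg--Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. 9 (1996), 845--918.

\end{thebibliography}

\end{document}
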